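\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nota}{Notations}
\newtheorem*{oftp}{Organization of this paper}

\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\PGO}{PGO}

\title[$R$-equivalence and rational equivalence]{On $R$-equivalence and rational equivalence for reductive groups of classical type}
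\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a field of characteristic zero whose simple factors are of type $\mathrm{A}$, $\mathrm{B}$ or $\mathrm{C}$, or are attached to quadratic forms. We prove that two rational points of $G$ are $R$-equivalent if and only if they are rationally equivalent on a smooth compactification. There is no condition on the center or on the isogeny type. For tori, this is a theorem of Colliot-Th\'el\`ene and Sansuc. It follows that $R$-equivalence on $G$, and the obstruction to weak approximation which it defines, descend along extensions of coprime degrees. It also follows that a decomposition of the diagonal forces $G$ to be universally $R$-trivial. The proof constructs norm maps on $R$-equivalence classes without computing these classes.
\end{abstract}

\maketitle
\tableofcontents

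\section{Introduction}\label{intr}

Let $k$ be a field of characteristic zero, and $G$ a connected reductive group over $k$. Two points of $G(k)$ are \emph{$R$-equivalent} if they are values of a rational map $\bP^1_k\dashrightarrow G$ at $k$-points. The classes form a group $G(k)/R$. Choose a smooth projective compactification $X$ of $G$. Since $R$-equivalent points are rationally equivalent, there is a map
\[
\mathrm{cl}_G\colon G(k)/R\rightarrow \CH_0(X);\ g\mapsto [g].
\]
This paper is concerned with the following question, which does not depend on $X$.
\begin{itemize}
\item[(I$_G$)] Is $\mathrm{cl}_G$ injective?
\end{itemize}

The two sides are of different natures. The Chow group is defined by curves of all genera and points of all degrees, and it has push-forward maps along finite extensions. The group $G(k)/R$ only sees rational curves over $k$, and it has no evident norm maps. For general varieties the two theories do not agree; see \cite{SA26}.

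If $G$ is a torus, then (I$_G$) is affirmative by Colliot-Th\'el\`ene and Sansuc \cite{CS77}; see also \cite{Mer08}. They identify $G(k)/R$ with $H^1(k,S)$ for a flasque torus $S$, and this identification extends to zero-cycles. Their theory is a basic tool for weak approximation. Our starting point is the work of Oki \cite{Oki21}. He uses $R$-equivalence on the cocenter of a unitary similitude group, together with descent along extensions of odd degree, to study a question of Bruhat and Tits and the Hecke action on the components of Shimura varieties. Over a general field, a reductive group can no longer be replaced by its cocenter. We ask how much of the theory for tori remains true for the group itself.

For several absolutely almost simple groups, $G(k)/R$ has been computed: for $\mathrm{SL}_1(A)$ by Voskresenski\u{\i} \cite{Vos98}, for special unitary groups and spinor groups of quadratic forms by Chernousov and Merkurjev \cite{CM98}, \cite{CM01}, and for adjoint classical groups by Merkurjev \cite{Mer96b}. These formulas take values in functors with transfers. One can extract (I$_G$) from them, and we do not regard these cases as new. We know of no such formula for a general reductive group. The difficulty is the kernel of $G^{\mathrm{sc}}(k)/R\rightarrow G(k)/R$, which depends on how the center and the simple factors are glued together.

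\subsection{Main theorems}

Write $G^{\mathrm{ad}}=\prod_i\Res_{k_i/k}G_i$ with $G_i$ absolutely simple. We say that $G$ \emph{satisfies} (c) if one of the following holds for each $i$:
\begin{itemize}
\item[(c1)] $G_i$ is of type $\mathrm{A}$ (inner or outer), $\mathrm{B}$ or $\mathrm{C}$;
\item[(c2)] $G_i=\PGO^{+}(q)$ for a quadratic form $q$ of even dimension;
\item[(c3)] $G_i=\PGO^{+}(A,\sigma)$ for a central simple algebra $A$ of even degree with orthogonal involution $\sigma$, and $G\rightarrow \Res_{k_i/k}G_i$ lifts to a homomorphism $G\rightarrow \Res_{k_i/k}\SO(A,\sigma)$.
\end{itemize}
This condition is stable under field extensions. It holds for all tori, for all unitary and symplectic similitude groups, and for all simply connected classical groups.

\begin{thm}\label{mth1}
If $G$ satisfies \emph{(c)}, then two points of $G(k)$ are $R$-equivalent if and only if they have the same class in $\CH_0(X)$.
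\end{thm}

For groups of arbitrary type, we show that only the simply connected cover can contribute to a failure of (I$_G$).

\begin{thm}\label{mth2}
Let $G$ be any connected reductive group, and let $g,g'\in G(k)$ have the same class in $\CH_0(X)$. Then $gg'^{-1}$ is $R$-equivalent to an element of the image of $G^{\mathrm{sc}}(k)$.
\end{thm}

Theorem \ref{mth1} and its proof have the following consequences. The first one is an analogue of Springer's theorem on quadratic forms.

\begin{cor}\label{mcor}
Suppose that $G$ satisfies \emph{(c)}. Let $L_1,\ldots,L_m$ be finite extensions of $k$ whose degrees have greatest common divisor $1$.
\begin{enumerate}
\item[(i)] The map $G(k)/R\rightarrow \prod_j G(L_j)/R$ is injective.
\item[(ii)] Let $\Sigma$ be a finite set of discrete valuations of $k$, and put $k_\Sigma:=\prod_{v\in\Sigma}k_v$. If $G(L_j)\rightarrow G(L_j\otimes_k k_\Sigma)/R$ is surjective for all $j$, then so is $G(k)\rightarrow G(k_\Sigma)/R$.
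\item[(iii)] The variety $X$ is universally $\CH_0$-trivial if and only if $G(F)/R=1$ for all field extensions $F/k$.
\item[(iv)] If $\CH_0(X)$ is finitely generated, then $G(k)/R$ is finite.
\end{enumerate}
\end{cor}

\begin{rem}
\begin{enumerate}
\item[(i)] The surjectivity in Corollary \ref{mcor} (ii) is necessary for weak approximation at $\Sigma$. It is also sufficient for tori, and for simply connected absolutely almost simple groups by Sawant \cite[Theorem 3]{Saw26}. For simply connected $G$, the conditions in (iii) are equivalent to retract rationality by \cite[Theorem 1]{Saw26}.
\item[(ii)] Theorem \ref{mth2} gives (I$_G$) whenever $G^{\mathrm{sc}}(k)\rightarrow G(k)/R$ is trivial. This applies to $\GO^{+}(A,\sigma)$ and $\PGO^{+}(A,\sigma)$ for every $A$, since $\SO(A,\sigma)$ is a rational variety.
\item[(iii)] We do not settle (I$_G$) in general. Half-spin groups of non-split algebras, trialitarian groups and groups of type $\mathrm{E}$ are not covered by Theorem \ref{mth1}. Nor do we obtain new results on Shimura varieties.
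\end{enumerate}
\end{rem}

\subsection{Norm maps on $R$-equivalence classes}

Suppose that the derived group $H$ of $G$ is simply connected. We enlarge the center of $G$ to get a group $E$ in which every point of $H$ is $R$-trivial. Let $\nu\colon E\rightarrow E/H$ be the projection. The norm principle says that $\N_{L/k}\nu(\gamma)$ lifts to $E(k)$ for every $\gamma\in E(L)$. The lift is ambiguous by an element of $H(k)$, so it seems to carry no information on $H(k)/R$.

The main point is to apply the norm principle only once, to the \emph{generic} pair $(L,\gamma)$ of a given degree. This gives a lift which depends rationally on $(L,\gamma)$. Along a rational curve, such a lift is controlled by $\nu$ up to $R$-trivial elements of $H$. We obtain maps
\[
\cN_L\colon G(L)/R\rightarrow G(k)/R.
\]
We do not know whether they are homomorphisms, and we do not need it. We prove that they are constant on families of effective zero-cycles over $\bP^1$, and that a common summand of two cycles can be cancelled. These two properties imply Theorem \ref{mth1}.

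The norm principle which we use is due to Gille \cite{Gil97}, Merkurjev \cite{Mer96a} and Barquero--Merkurjev \cite{BM02}, except in the case (c2). That case was studied in \cite{BCM19}, where it is reduced to quadratic extensions, and we include a complete proof of it. The use of families of \'etale subschemes to compare $R$-equivalence with rational equivalence appears in the work of Krashen \cite{Kra10} on projective homogeneous varieties.

\begin{oftp}
Section \ref{prel} collects the known results which we use. In Section \ref{envl}, we construct the group $E$ under the condition (c). Section \ref{nmap} contains the construction of the norm maps, and is the core of the paper. The main theorems and the corollary are proved in Section \ref{prfs}.
\end{oftp}

\begin{nota}
\begin{itemize}
\item All fields have characteristic zero, and reductive groups are connected.
\item For a field $F$, let $\cO_F\subset F(t)$ be the semilocal ring of $\A^1_F$ at $0$ and $1$. We put
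\[
RG(F):=\{\gamma(0)\gamma(1)^{-1}\mid \gamma\in G(\cO_F)\}.
\]
This is a normal subgroup of $G(F)$, and $G(F)/R=G(F)/RG(F)$.
\item For a finite product of fields $L=\prod_i L_i$, we put $RG(L):=\prod_i RG(L_i)$. If $L$ is \'etale over $F$, then $RG(L)=R(\Res_{L/F}G_L)(F)$.
\item A torus is \emph{induced} if it is of the form $\Res_{L/F}\G_m$ with $L$ \'etale over $F$. For classical groups we follow \cite{KMRT}, but we write $\SO$ for $\mathrm{O}^{+}$.
\end{itemize}
\end{nota}

\section{Preliminaries}\label{prel}

\subsection{General theory of $R$-equivalence}

\begin{prop}\label{rgen}
Let $G$ be a reductive group over a field $F$.
\begin{enumerate}
\item[(i)] The subgroup $RG(F)$ is Zariski dense in $G$, and $RG(F((t)))$ contains the kernel of $G(F[[t]])\rightarrow G(F)$.
\item[(ii)] The map $G(F)/R\rightarrow G(F(t))/R$ is surjective.
\item[(iii)] The map $G(F)/R\rightarrow G(F((t)))/R$ is bijective.
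\item[(iv)] If $G_1$ is a central extension of $G$ by an induced torus, then $G_1(F)\rightarrow G(F)$ is surjective and $G_1(F)/R\cong G(F)/R$.
\end{enumerate}
\end{prop}

\begin{proof}
(i): The group $G$ is unirational. After a translation, there is a morphism $f\colon U\rightarrow G$ from an open subset of an affine space which is smooth at an $F$-point lying over $1$. We have $f(U(F'))\subset RG(F')$ for every $F'/F$. This gives the density, and Hensel's lemma gives the second assertion.

(ii): Let $\xi\in G(F(t))$ be regular at $c\in F$. The curve $u\mapsto \xi(ut+(1-u)c)$ joins $\xi(c)$ to $\xi$.

(iii): This is a theorem of Gille \cite{Gil04}. See also \cite[Theorem 2.4]{Ces26}.

(iv): An induced torus is rational, and it has no non-trivial torsors over $F$ or $\cO_F$.
\end{proof}

\subsection{Zero-cycles}

\begin{lem}\label{move}
Let $g\neq g'$ be points of $G(k)$ with the same class in $\CH_0(X)$. Then there are a smooth projective curve $C$, not necessarily connected, a finite morphism $C\rightarrow \bP^1_k$, a rational map $\gam\colon C\dashrightarrow G$ defined along the fibers $C_0$ and $C_1$, and an effective zero-cycle $z$ on $G$ such that
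\[
\gamma_*[C_0]=[g]+z,\qquad \gamma_*[C_1]=[g']+z
\]
as cycles.
\end{lem}

\begin{proof}
We use the moving lemma for the cycle complex of a smooth projective variety (\cite{Blo86}, \cite[Part I, Chapter II, \S 3.5]{Lev98}). It says that the cycles meeting a given finite set of subvarieties properly on all faces form a quasi-isomorphic subcomplex. Apply it to the components of $X\setminus G$. We get a one-cycle $W$ on $X\times\A^1$ with $W_0-W_1=[g]-[g']$, each component of which meets $X\times\{0,1\}$ properly and only in $G\times\{0,1\}$.

Discard the components which do not dominate $\A^1$. Replace each term with negative coefficient by minus its image under $t\mapsto 1-t$. This makes $W$ effective and does not change $W_0-W_1$. Let $C$ be the disjoint union of the smooth projective models of the components, repeated according to their multiplicities. As $g\neq g'$, the cycle $z:=W_0-[g]=W_1-[g']$ is effective.
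\end{proof}

\subsection{The norm principle}

\begin{thm}\label{npkn}
Let $\nu\colon M\rightarrow T$ be a homomorphism from a reductive group to a torus over $F$, and $L/F$ a finite extension.
\begin{enumerate}
\item[(i)] \emph{(\cite{Mer96a}, \cite{Gil97})} We have $\N_{L/F}\nu(RM(L))\subset \nu(RM(F))$.
\item[(ii)] \emph{(\cite{BM02})} If the Dynkin diagram of $M$ has no component of type $\mathrm{D}_n$ $(n\geq 4)$, $\mathrm{E}_6$ or $\mathrm{E}_7$, then $\N_{L/F}\nu(M(L))\subset \nu(M(F))$.
\end{enumerate}
\end{thm}

Let $1\rightarrow\mu\rightarrow\widetilde{M}\rightarrow M\rightarrow 1$ be a central extension of a reductive group $M$ by a finite group $\mu$, with connecting homomorphisms $\delta\colon M(F)\rightarrow H^1(F,\mu)$. We say that $\widetilde{M}\rightarrow M$ \emph{satisfies the norm principle} if
\[
\Cor_{L/F}\delta(M(L))\subset\delta(M(F))
\]
for all extensions $F$ of the base field and all finite extensions $L/F$. The inclusion then holds for all finite \'etale $F$-algebras $L$. This property is stable under products, and under Weil restrictions by Shapiro's lemma.

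\begin{lem}\label{npis}
The extension $\widetilde{M}\rightarrow M$ satisfies the norm principle if $M$ is a rational variety, or if all simple factors of $M$ are of type $\mathrm{A}$, $\mathrm{B}$ or $\mathrm{C}$.
\end{lem}

\begin{proof}
Embed $\mu$ in an induced torus $P$, and put $M':=(\widetilde{M}\times P)/\mu$. This is a central extension of $M$ by $P$, so it is reductive and $M'(F)\rightarrow M(F)$ is surjective. Up to sign, the composite of this surjection with $\delta$ is
\[
M'(F)\rightarrow (P/\mu)(F)\rightarrow H^1(F,\mu).
\]
The second map takes norms to corestrictions. Apply Theorem \ref{npkn} to $M'\rightarrow P/\mu$. If $M$ is rational, note that $M'(L)=RM'(L)$ by Proposition \ref{rgen} (iv).
\end{proof}

\section{Envelopes of classical groups}\label{envl}

\subsection{Similitudes of quadratic forms}

\begin{prop}\label{npqf}
For a non-degenerate quadratic space $(V,q)$ of even dimension, the extension $\Spin(q)\rightarrow\PGO^{+}(q)$ satisfies the norm principle.
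\end{prop}

\begin{proof}
Let $Z$ be the kernel. The factorization through $\SO(q)$ gives an exact sequence $1\rightarrow\mu_2\rightarrow Z\rightarrow\mu_2\rightarrow 1$. Points of $\PGO^{+}(q)$ over a field lift to $\GO^{+}(q)$, so we regard $\delta$ as a map on proper similitudes. The image of $\delta(g)$ in $H^1(F,\mu_2)=F^{\times}/F^{\times 2}$ is the multiplier of $g$. Put
\begin{gather*}
\Delta(F):=\delta(\GO^{+}(q)(F)),\qquad B(F):=\delta(\SO(q)(F)),\\
K(F):=\ker\bigl(H^1(F,Z)\rightarrow H^1(F,\mu_2)\bigr).
\end{gather*}
Then $K(F)$ is a quotient of $F^{\times}/F^{\times 2}$, its subgroup $B(F)$ is the image of the spinor norms, and $\Delta(F)\cap K(F)=B(F)$. Since $\SO(q)$ is rational, Lemma \ref{npis} shows that $B$ is stable under corestriction. Hence $K/B$ injects under extensions of odd degree.

Let $g\in\GO^{+}(q)(L)$ have multiplier $x$. By Scharlau's norm principle \cite[Chapter VII, \S 4]{Lam05}, $\N_{L/F}(x)$ is the multiplier of a similitude $g_0$ over $F$. We make $g_0$ proper by composing with a reflection if necessary. Then
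\[
\varepsilon:=\Cor_{L/F}\delta(g)-\delta(g_0)
\]
lies in $K(F)$, and the assertion for $g$ is equivalent to $\varepsilon\in B(F)$. It may therefore be checked over the fixed field of a pro-$2$ Sylow subgroup of the absolute Galois group of $F$. Every finite extension of that field is a tower of quadratic extensions. So it is enough to treat a quadratic extension $L=F(\sqrt{a})$.

If $q$ is isotropic over $F$, then $B(F)=K(F)$ and we are done. Suppose that it is anisotropic. As $B$ is stable under corestriction, we may replace $g$ by any proper similitude over $L$ with multiplier $x$. In particular, we may assume that $x$ is not a square in $L$. Let $b$ be the symmetric bilinear form with $b(v,v)=q(v)$.

\textbf{Step 1.} \emph{There is a self-adjoint $s\in\End_L(V_L)$ with $s^2=x$.}

Take $v\in V_L$ with $q(v)\neq 0$. The Gram determinant of $v,gv$ is $xq(v)^2-b(v,gv)^2$, which is non-zero since $x$ is not a square. On the plane spanned by these vectors, $v\mapsto gv\mapsto xv$ defines a self-adjoint operator with square $x$. It is a similitude with multiplier $x$. By Witt cancellation, the orthogonal complement of the plane also has a similitude with multiplier $x$. The claim follows by induction.

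\textbf{Step 2.} \emph{There is an orthogonal decomposition of $(V,q)$ into spaces $(V_i,\Tr_{F_i/F}\circ q_i)$, where $q_i$ is a form of dimension $2$ or $4$ over a finite extension $F_i/F$, such that $s$ induces a similitude of $q_i\otimes_F L$ with multiplier $x$.}

Write $s=s_1+\sqrt{a}\,s_2$ with $s_1,s_2\in\End_F(V)$, and put $\overline{s}:=s_1-\sqrt{a}\,s_2$. Let $\Lambda$ be the $F$-algebra generated by the self-adjoint operators $s_1$ and $s_2$. The element $c:=s\overline{s}+\overline{s}s$ of $\Lambda$ is self-adjoint. It is central because $s^2$ and $\overline{s}^2$ are scalars. Moreover, $\Lambda\otimes_F L$ is spanned over $L[c]$ by $1,s,\overline{s},s\overline{s}$.

Since $q$ is anisotropic and $\Lambda$ is stable under adjoints, $V$ is an orthogonal sum of simple $\Lambda$-modules $V_i$. The image $\Lambda_i$ of $\Lambda$ in $\End_F(V_i)$ is a simple algebra.
\begin{itemize}
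\item Suppose that $\Lambda_i$ is commutative. Then $\Lambda_i\otimes_F L$ is spanned over $L$ by $1,s,\overline{s},s\overline{s}$, so $\dim_F V_i\leq 4$. This dimension is even since $x$ is not a square. Put $F_i:=F$.
\item Otherwise, let $F_i$ be the image of $F[c]$. It is a central subfield of $\Lambda_i$, and $\dim_{F_i}\Lambda_i\leq 4$. So $\Lambda_i$ is a quaternion algebra over $F_i$, and $\dim_{F_i}V_i$ is $2$ or $4$.
\end{itemize}
In both cases $F_i$ acts by self-adjoint operators. Hence $b|_{V_i}=\Tr_{F_i/F}\circ b_i$ for a unique symmetric $F_i$-bilinear form $b_i$. The operator $s$ is $F_i\otimes_F L$-linear, is self-adjoint for $b_i$, and has square $x$. This proves the claim.

\textbf{Step 3.} Let $M$ be the subgroup of $\G_m\times\prod_i\Res_{F_i/F}\GO^{+}(q_i)$ consisting of the $(y,(g_i))$ such that every $g_i$ has multiplier $y$. It is an extension of $\G_m$ by $\prod_i\Res_{F_i/F}\SO(q_i)$. Thus $M$ is connected reductive, and its simple factors are of type $\mathrm{A}_1$. It acts on $(V,q)$ by similitudes, which are proper since $M$ is connected.

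Compose $s|_{V_i}$ with a reflection over each factor of $F_i\otimes_F L$ where it is improper. We get a point of $M(L)$ with multiplier $x$, and we may take it as $g$. Now apply Lemma \ref{npis} to the pull-back of $\Spin(q)\rightarrow\PGO^{+}(q)$ to $M$. It gives $\Cor_{L/F}\delta(g)\in\delta(M(F))\subset\Delta(F)$.
\end{proof}

\subsection{Construction of good envelopes}

\begin{dfn}\label{good}
Let $G$ be a reductive $k$-group whose derived group $H$ is simply connected. A \emph{good envelope} of $G$ is a reductive $k$-group $E\supset G$ with derived group $H$ such that the following hold for all extensions $F/k$. Here $\nu\colon E\rightarrow T:=E/H$ is the projection.
\begin{itemize}
\item[(E)] We have $H(F)\subset RE(F)$.
\item[(N)] We have $\N_{L/F}\nu(E(L))\subset\nu(E(F))$ for all finite \'etale $F$-algebras $L$.
\end{itemize}
\end{dfn}

Note that $G=\nu^{-1}(D)$ for the subtorus $D:=G/H$ of $T$.

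\begin{prop}\label{exen}
If $G$ satisfies \emph{(c)} and its derived group $H$ is simply connected, then $G$ has a good envelope.
\end{prop}

\begin{proof}
Write $H=\prod_i\Res_{k_i/k}H_i$, where $H_i$ is the simply connected cover of $G_i$. Let $\mu_i$ be the center of $H_i$ in the cases (c1) and (c2), and the kernel of $H_i\rightarrow\SO(A,\sigma)$ in the case (c3). Put $\mu:=\prod_i\Res_{k_i/k}\mu_i$.

Let $S$ be the connected center of $G$, and put $\mu_0:=H\cap S$. In the case (c3), the lift $G\rightarrow\Res_{k_i/k}\SO(A,\sigma)$ is trivial on $S$ and restricts to the canonical map on $H$. Hence $\mu_0\subset\mu$. Embed $\mu$ in an induced torus $P$, and form the central products
\[
S':=(S\times P)/\mu_0,\qquad E:=(H\times S')/\mu.
\]
The subtori $S$ and $P$ of $S'$ meet in $\mu_0$. Hence $E$ contains both $G=(H\times S)/\mu_0$ and $E':=(H\times P)/\mu$. Its derived group is $H$.

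(E): Each map $H_i\rightarrow H_i/\mu_i$ factors through a group which is a rational variety. This is $\mathrm{GL}_1(A)$ or $\mathrm{U}(A,\sigma)$ in type $\mathrm{A}$, the symplectic group in type $\mathrm{C}$, and the special orthogonal group in types $\mathrm{B}$ and $\mathrm{D}$. The groups of isometries are rational by the Cayley transform. Thus $H(F)\rightarrow(H/\mu)(F)/R$ is trivial. Since $E'$ is a central extension of $H/\mu$ by $P$, Proposition \ref{rgen} (iv) gives $H(F)\subset RE'(F)\subset RE(F)$.

(N): We have $T=S'/\mu$. A point of $T(F)$ lifts to $E(F)$ if and only if its image in $H^1(F,\mu)$ lies in $\delta((H/\mu)(F))$. So it is enough that $H\rightarrow H/\mu$ satisfies the norm principle. This holds for each factor, by Lemma \ref{npis} in the cases (c1) and (c3), and by Proposition \ref{npqf} in the case (c2).
\end{proof}

\section{Norm maps on $R$-equivalence classes}\label{nmap}

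In this section, $G$ is a reductive $k$-group with simply connected derived group $H$, and $E$ is a good envelope of $G$. We make no assumption on the type of $G$. Note that $RH(F)$ is normal in $E(F)$. We will repeatedly use the following observation.
\begin{equation}\label{cnst}
\text{If }\Gamma\in E(\cO_F)\text{ and }\nu(\Gamma)\text{ is constant, then }\Gamma(0)\equiv\Gamma(1)\bmod RH(F).
\end{equation}
Indeed, $\Gamma\cdot\Gamma(1)^{-1}$ lies in $H(\cO_F)$.

\subsection{The generic norm}

Let $d\geq 1$. Let $Y_d$ be the $k$-variety of pairs $(f,\gamma)$, where $f$ is a monic separable polynomial of degree $d$ and $\gamma$ is a point of $E$ over the \'etale algebra defined by $f$. It is the Weil restriction of $E$ along a finite \'etale cover of an open subset of $\A^d$, so it is smooth and geometrically integral. There is a morphism
\[
n\colon Y_d\rightarrow T;\ (f,\gamma)\mapsto \N(\nu(\gamma)).
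\]
Apply (N) over the function field of $Y_d$. We get a dense open subset $U_d\subset Y_d$ and a morphism
\[
s\colon U_d\rightarrow E\quad\text{with}\quad\nu\circ s=n.
\]
\emph{We fix one such $s$ for each $d$, once and for all.}

Let $F/k$ be an extension, and $L$ an \'etale $F$-algebra of degree $d$. Sending a generator $a$ of $L$ to its characteristic polynomial defines a dominant rational map
\[
\Res_{L/F}(\A^1\times E)\dashrightarrow Y_{d,F}.
\]
Let $U_L$ be the preimage of $U_d$, which is a dense open subset. For a point $(a,\gamma)$ of $U_L$, we write $s(a,\gamma)$ for the value of $s$ at its image.

Let $\gamma\in E(L)$. A pair $(a,r)\in L\times RE(L)$ is \emph{admissible for $\gamma$} if both $(a,r)$ and $(a,\gamma r)$ lie in $U_L$. By Proposition \ref{rgen} (i), finitely many elements of $E(L)$ always have a common admissible pair.

\begin{dfn}
For $\gamma\in E(L)$ and a pair $(a,r)$ admissible for $\gamma$, we put
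\[
\cN_L(\gamma):=s(a,\gamma r)\,s(a,r)^{-1}\in E(F)/RH(F).
\]
\end{dfn}

\begin{prop}\label{nprp}
The class $\cN_L(\gamma)$ does not depend on $(a,r)$. It is compatible with isomorphisms of the pair $(L,\gamma)$ and with extensions of $F$. Moreover, the following hold.
\begin{enumerate}
\item[(i)] We have $\nu(\cN_L(\gamma))=\N_{L/F}\nu(\gamma)$ and $\cN_L(1)=1$.
\item[(ii)] The map $\cN_L$ induces a map $G(L)/R\rightarrow G(F)/R$.
\item[(iii)] Suppose $L=F\times L'$. For $u\in H(F)$, $g\in E(F)$ and $\gamma'\in E(L')$, we have
\[
\cN_L(ug,\gamma')=u\cdot\cN_L(g,\gamma').
\]
\end{enumerate}
\end{prop}

\begin{proof}
Two admissible pairs are the values at $0$ and $1$ of a point $(a(t),r(t))$ of $\Res_{L/F}(\A^1\times E)$ over $\cO_F$. Since $U_L$ is open and $\cO_F$ is semilocal, the element
\[
s(a(t),\gamma r(t))\,s(a(t),r(t))^{-1}
\]
is defined over $\cO_F$. Its image under $\nu$ is the constant $\N_{L/F}\nu(\gamma)$. The independence follows from \eqref{cnst}. The compatibilities and (i) are now clear.

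Let $\gamma(t)\in E(L\otimes_F\cO_F)$. Choose $(a,r)$ admissible for $\gamma(0)$ and $\gamma(1)$. Then $\Gamma:=s(a,\gamma(t)r)\,s(a,r)^{-1}$ lies in $E(\cO_F)$, and it satisfies
\begin{equation}\label{path}
\nu(\Gamma)=\N_{L/F}\nu(\gamma(t)),\qquad \Gamma(i)\equiv\cN_L(\gamma(i))\bmod RH(F)\quad(i=0,1).
\end{equation}

(ii): Recall that $G=\nu^{-1}(D)$. By (i), $\cN_L$ maps $G(L)$ to $G(F)/RH(F)$. If $\gamma(t)\in G(L\otimes_F\cO_F)$, then $\Gamma\in G(\cO_F)$ by \eqref{path}. Hence $\cN_L(\gamma(0))$ and $\cN_L(\gamma(1))$ are $R$-equivalent in $G$.

(iii): By (E), there is $u(t)\in E(\cO_F)$ with $u(0)=u$ and $u(1)=1$. Take $\Gamma$ as in \eqref{path} for $\gamma(t)=(u(t)g,\gamma')$. Then $\nu(u(t)^{-1}\Gamma)$ is constant. Hence \eqref{cnst} gives $u^{-1}\Gamma(0)\equiv\Gamma(1)$, as required.
\end{proof}

From now on, $\cN_L$ denotes the map $G(L)/R\rightarrow G(F)/R$.

\subsection{Norms of zero-cycles}

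The next lemma allows us to pass through ramified fibers. It relies on the fact that the same $s$ is used for all algebras of degree $d$.

\begin{lem}\label{mult}
Let $L_i/F$ be finitely many finite extensions, $\gamma_i\in G(L_i)$, and $M_i$ an \'etale $L_i$-algebra of degree $e_i$. Put $M:=\prod_i M_i$ and $M':=\prod_i L_i^{e_i}$, and regard $\gamma=(\gamma_i)$ as a point over either algebra. Then $\cN_M(\gamma)=\cN_{M'}(\gamma)$.
\end{lem}

\begin{proof}
Write $M_i=L_i[x]/(f_i)$ and $L_i^{e_i}=L_i[x]/(f'_i)$ with $f_i$ and $f'_i$ monic. Consider the \'etale $F(t)$-algebra
\[
\widetilde{M}:=\prod_i L_i(t)[x]/\bigl((1-t)f_i+tf'_i\bigr).
\]
By Proposition \ref{rgen} (ii), $\cN_{\widetilde{M}}(\gamma)$ comes from some $\xi\in G(F)/R$. By Hensel's lemma, $\widetilde{M}\otimes_{F(t)}F((t))$ is isomorphic to $M\otimes_F F((t))$ as an algebra over $\prod_i L_i((t))$. Hence $\xi$ and $\cN_M(\gamma)$ agree over $F((t))$. They are equal by Proposition \ref{rgen} (iii). The same argument at $t=1$ gives $\xi=\cN_{M'}(\gamma)$.
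\end{proof}

\begin{dfn}
Let $z=\sum_i e_i[p_i]$ be a non-zero effective zero-cycle on $G$. Put $L:=\prod_i k(p_i)^{e_i}$, and let $\gamma\in G(L)$ be the tautological point. We define
\[
\cN(z):=\cN_L(\gamma)\in G(k)/R.
\]
\end{dfn}

\begin{prop}\label{recp}
Let $C$ be a smooth projective curve which is finite over $\bP^1_k$, and $\gamma\colon C\dashrightarrow G$ a rational map defined along $C_0$ and $C_1$. Then
\[
\cN(\gamma_*[C_0])=\cN(\gamma_*[C_1]).
\]
\end{prop}

\begin{proof}
Let $L$ be the ring of rational functions on $C$. It is \'etale over $k(t)$, and $\gamma\in G(L)$. By Proposition \ref{rgen} (ii), $\cN_L(\gamma)$ comes from some $\xi\in G(k)/R$. By symmetry, it is enough to prove $\xi=\cN(\gamma_*[C_0])$. By Proposition \ref{rgen} (iii), this may be checked over $k((t))$.

We have $L\otimes_{k(t)}k((t))=\prod_{w\in C_0}L_w$. The algebraic closure of $k$ in $L_w$ is identified with the residue field $k(w)$. The degree of $L_w$ over $k(w)((t))$ is the ramification index $e_w$. By Proposition \ref{rgen} (i), the point $\gamma\in G(L_w)$ is $R$-equivalent to the constant point $\gamma(w)\in G(k(w))$. By Proposition \ref{nprp} (ii), we may replace $\gamma$ by $(\gamma(w))_w$.

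For a closed point $p$ of $G$, let $M_p$ be the product of the $L_w$ such that $w$ maps to $p$. It is an \'etale $k(p)((t))$-algebra of degree
\[
\sum_{w\mapsto p}e_w\,[k(w):k(p)],
\]
which is the multiplicity of $p$ in $\gamma_*[C_0]$. The component of $(\gamma(w))_w$ in $G(M_p)$ comes from the tautological point of $G(k(p))$. The desired equality follows from Lemma \ref{mult} over $k((t))$.
\end{proof}

\section{Rational equivalence on reductive groups}\label{prfs}

\subsection{Reduction to a simply connected derived group}

Choose a $z$-extension $G_1\rightarrow G$, that is, a central extension by an induced torus $P$ such that the derived group of $G_1$ is simply connected. If $G$ satisfies (c), then so does $G_1$. By Proposition \ref{rgen} (iv), the two groups have the same $R$-equivalence classes over every extension of $k$.

Choose a smooth projective compactification $X_1$ of $G_1$ such that $G_1\rightarrow G$ extends to $\pi\colon X_1\rightarrow X$. The $P$-torsor $G_1\rightarrow G$ is generically trivial, so $X_1$ is birational over $X$ to $X\times\bP^{\dim P}$. By the birational invariance of $\CH_0$ (\cite[Example 16.1.11]{Ful98}), $\pi_*\colon\CH_0(X_1)\rightarrow\CH_0(X)$ is bijective.

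Hence we may replace $G$ by $G_1$ in all the assertions of Section \ref{intr}. \emph{For the rest of the paper, the derived group $H$ of $G$ is simply connected.} We write $\nu\colon G\rightarrow D=G/H$ for the projection.

\subsection{Proofs of the main theorems}

By Proposition \ref{exen}, Theorem \ref{mth1} is a special case of the following.

\begin{thm}\label{injg}
If $G$ has a good envelope, then $\mathrm{cl}_G$ is injective.
\end{thm}

\begin{proof}
Let $g\neq g'$ have the same class in $\CH_0(X)$. By Lemma \ref{move} and Proposition \ref{recp}, there is an effective zero-cycle $z$ on $G$ with $\cN([g]+z)=\cN([g']+z)$. Let $L'$ and $\gamma'\in G(L')$ be the algebra and the point attached to $z$, and put $L:=k\times L'$. Then
\begin{equation}\label{equl}
\cN_L(g,\gamma')=\cN_L(g',\gamma')\quad\text{in }G(k)/R.
\end{equation}
Apply $\nu$ to \eqref{equl}. By Proposition \ref{nprp} (i), we get $\nu(g)=\nu(rg')$ for some $r\in RG(k)$. So $g=urg'$ with $u\in H(k)$. By Proposition \ref{nprp} (iii) and (ii), we have
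\[
\cN_L(g,\gamma')=u\cdot\cN_L(rg',\gamma')=u\cdot\cN_L(g',\gamma')\quad\text{in }G(k)/R.
\]
Comparing this with \eqref{equl}, we find $u\in RG(k)$. Therefore $g$ and $g'$ are $R$-equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mth2}]
We may assume $g\neq g'$. Take $C$ and $\gamma$ as in Lemma \ref{move}, and let $L$ be the ring of rational functions on $C$. The element $\N_{L/k(t)}\nu(\gamma)$ of $D(k(t))$ is regular on an open subset $U\subset\A^1$ containing $0$ and $1$. Divide it by its value at $1$. We get $\varphi\in D(U)$ with
\[
\varphi(1)=1,\qquad\varphi(0)=\nu(gg'^{-1}).
\]
Let $Q\rightarrow U$ be the pull-back of the $H$-torsor $G\rightarrow D$ along $\varphi$.

We claim that $Q$ extends to $\A^1$. Let $x\in\A^1\setminus U$, let $K_x$ be the completion of $k(t)$ at $x$, and let $w$ be a point of $C$ above $x$. By Proposition \ref{rgen} (iii), we have $\gamma\in G(k(w))\cdot RG(L_w)$. The norm from $L_w$ to $K_x$ maps $D(k(w))$ into $D(k(x))$. It maps $\nu(RG(L_w))$ into $\nu(G(K_x))$ by Theorem \ref{npkn} (i). Hence
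\[
\varphi\in D(k(x))\cdot\nu(G(K_x)).
\]
Thus $Q_{K_x}$ comes from an $H$-torsor over $k(x)$, and it extends over the valuation ring of $K_x$. The claim follows by gluing.

By the theorem of Raghunathan and Ramanathan \cite{RR84}, every $H$-torsor over $\A^1_k$ comes from $k$, since $k$ has characteristic zero. The fiber of $Q$ at $1$ is trivial, so $Q$ is trivial. Hence $\varphi=\nu(\Gamma)$ for some $\Gamma\in G(U)$. The element $\Gamma(0)\Gamma(1)^{-1}$ lies in $RG(k)$ and has the same image in $D(k)$ as $gg'^{-1}$. Therefore $gg'^{-1}\in H(k)\cdot RG(k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mcor}]
Put $d_j:=[L_j:k]$.

(i): Suppose that $g\in G(k)$ is $R$-trivial over every $L_j$. Then $[g]-[1]\in\CH_0(X)$ is killed by every $d_j$, so it is zero. Apply Theorem \ref{mth1}.

(ii): Put $\Pi:=G(k_\Sigma)/R$. Let $I$ and $J$ be the images of $G(k)$ and $H(k_\Sigma)$ in $\Pi$. For $g\in\Pi$, let $n_j(g)\in\Pi$ be obtained by extending scalars to $L_j\otimes_k k_\Sigma$ and applying the maps $\cN_{L_j\otimes_k k_v}$. By hypothesis, the extension of $g$ comes from $G(L_j)$. The norm maps commute with the extensions $k_v/k$, so $n_j(g)\in I$.

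By Proposition \ref{nprp} (i), we have $n_j(g)\equiv g^{d_j}\bmod J$. The $d_j$ are coprime, so $\Pi=IJ$. Now let $u\in J$. By Lemma \ref{mult}, we may compute $n_j(u)$ with the split algebras $k_v^{d_j}$. Applying Proposition \ref{nprp} (iii) to each factor gives $n_j(u)=u^{d_j}$. Hence $u\in I$, and therefore $\Pi=I$.

(iii): If $\deg\colon\CH_0(X_F)\rightarrow\mathbb{Z}$ is injective, then $G(F)/R=1$ by Theorem \ref{mth1} over $F$. Conversely, suppose that $G(F)/R=1$ for all $F$. A closed point $p$ of $G_F$ is $R$-equivalent to $1$ over its residue field, so $[p]=\deg(p)[1]$ in $\CH_0(X_F)$. Such points generate $\CH_0(X_F)$ by the moving lemma.

(iv): The group $G$ splits over a finite extension of $k$, say of degree $d$, and it is a rational variety there. Hence $d([g]-[1])=0$ for all $g\in G(k)$. By Theorem \ref{mth1}, the set $G(k)/R$ injects into the $d$-torsion subgroup of $\CH_0(X)$, which is finite.
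\end{proof}

\end{document}
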